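\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amscd,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Supp}{\operatorname{Supp}}

\begin{document}

\title[Twisted one-forms and nef quotients]{Zeros of twisted one-forms and nef quotients of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a smooth complex projective variety of general type, every holomorphic one-form with values in a nef line bundle has a zero.
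More generally, if the tangent bundle of a smooth projective $n$-fold has a nef quotient bundle of rank $k$, then the canonical class has numerical dimension at most $n-k$.
This extends the Popa--Schnell inequality from trivial to arbitrary nef quotients.
No integrability is assumed, and the bound is attained by simply connected varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{One-forms with values in a nef line bundle}
Let $X$ be a smooth complex projective variety of dimension $n$ and let $k\geq 1$. Consider the following properties:
\begin{enumerate}[(A)]
\item $X$ carries $k$ holomorphic one-forms which are linearly independent at every point;
\item $X$ has a smooth morphism onto a projective homogeneous variety of dimension $k$;
\item there is a surjection $T_X\to Q$ onto a nef vector bundle of rank $k$.
\end{enumerate}
Both (A) and (B) imply (C).
Popa and Schnell \cite{PS} proved that (A) forces $\kappa(X)\leq n-k$, which confirmed conjectures of Hacon--Kov\'acs \cite{HK} and Luo--Zhang \cite{LZ}.
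Concerning (B), Viehweg and Zuo \cite{VZ} proved that a variety of general type has no smooth morphism to $\CP^1$.

These results raise the question whether (C) alone implies $\kappa(X)\leq n-k$.
We have not seen this stated as a conjecture, but to our knowledge the answer was unknown already for $k=1$.
The arguments of \cite{PS,VZ} apply Hodge theory to direct images under a morphism to an abelian variety or a curve.
Under (C) there need not be such a morphism, and the kernel of $T_X\to Q$ need not even be a foliation.

We answer the question affirmatively, for all $n$ and $k$.
A quotient line bundle $M$ of $T_X$ is the same as a nowhere vanishing section of $\Omega_X^1\otimes M$, and in this case we prove the following.

\begin{theorem}\label{thm:line}
Let $X$ be a smooth complex projective variety and let $M$ be a nef line bundle such that $K_X+M$ is big.
Then every section of $\Omega^1_X\otimes M$ has a zero.
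In particular, this holds for every nef line bundle on a variety of general type.
\end{theorem}

\subsection{Quotients of higher rank}
Our main result allows logarithmic poles. It bounds the numerical dimension $\nu$ of \cite{BDPP}, which is at least the Iitaka dimension $\kappa$; see Section \ref{subsec:nu}.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n$ and let $D$ be a reduced simple normal crossing divisor on $X$, possibly zero.
Suppose that there is a surjection
$$
T_X(-\log D)\longrightarrow Q
$$
onto a nef vector bundle of rank $k\geq 1$. Then:
\begin{enumerate}[(1)]
\item $\kappa(K_X+D)\leq \nu(K_X+D)\leq n-k$;
\item if $K_X+D$ is pseudo-effective, then the tautological line bundle $\OO_{\CP(Q)}(1)$ has numerical dimension at most $n-1$.
\end{enumerate}
\end{theorem}

Equality holds in (1) for the product of a $k$-dimensional abelian variety with a variety of general type. It holds in (2) when $X$ is an abelian variety and $Q=T_X$.

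By a theorem of Andreatta and Wi\'sniewski \cite{AW}, an ample locally free subsheaf of $T_X$ exists only on projective space.
Ample quotients also occur elsewhere, for instance on all Fano contact manifolds.
Item (2) gives the following restriction on them.

\begin{corollary}\label{cor:uniruled}
Let $X$ be a smooth complex projective variety.
If $T_X$ has a nonzero quotient bundle $Q$ such that $\OO_{\CP(Q)}(1)$ is nef and big, for instance an ample one, then $X$ is uniruled.
\end{corollary}

\subsection{Simply connected examples}
One cannot reduce Theorem \ref{thm:main} to the case (A) by \'etale covers or birational modifications, not even when the bound is attained.

\begin{theorem}\label{thm:example}
There is a simply connected smooth projective threefold $X$ with $K_X$ nef and $\kappa(X)=2$, and a nef line bundle $M$ on $X$, such that $\Omega^1_X\otimes M$ has a section without zeros.
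\end{theorem}

The $k$-th power of this threefold is a simply connected variety of dimension $n=3k$ which satisfies (C) and has Kodaira dimension $n-k$.

\subsection{Earlier work and the method}
Zhang \cite{Zh} proved that one-forms have zeros if $K_X$ is ample.
In that case it suffices to compare the Koszul complex of the form with the Akizuki--Nakano vanishing theorem, and a nef twist causes no difficulty.
Arguments of this type for families over curves go back to Migliorini \cite{Mi} and Kov\'acs \cite{Kov}.
The difficulty in general lies in the base loci of the pluricanonical systems.

For untwisted forms, threefolds were treated in \cite{LZ}, smooth minimal models in \cite{HK}, and the general case in \cite{PS}.
Wei \cite{We} proved the logarithmic version, and Villadsen \cite{Vi} gave a proof of the Popa--Schnell theorem by classical Hodge theory.
For recent work on (A), see \cite{DHLW,Pi}.

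As in \cite{VZ,PS,Vi}, we map a twisted Koszul complex to a complex of forms on an auxiliary variety and follow one distinguished section.
We take no direct images.
Instead, we show that the section survives by the logarithmic vanishing theorem of Esnault and Viehweg \cite{EV}, which tolerates nef twists.
This works on any generically finite cover of $X$, and so we can reduce quotients of higher rank to line bundles on complete intersections in $\CP(Q)$.
Neither the existence of minimal models nor abundance is used.

\subsection{Why nef bundles?}
Products of curves of genus at least two show that some positivity of $Q$ is needed.
It is not enough that $\det Q$ be nef.
Indeed, let $X$ be a smooth ample divisor in an abelian fourfold.
A holomorphic symplectic form restricts to a two-form of constant rank two on $X$, and the quotient of $T_X$ by its kernel has trivial determinant, while $\kappa(X)=3$.
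Threefolds of general type with nowhere vanishing two-forms were found by Campana and Peternell \cite[Example 1.3.3]{CP}.

We do not know whether the last assertion of Theorem \ref{thm:line} holds for all pseudo-effective $M$.
Our proof of Theorem \ref{thm:main} uses hyperplane sections and does not cover non-projective K\"ahler manifolds.

\subsection*{Conventions and notation}
Varieties are irreducible, of positive dimension and defined over $\C$.
We write snc for simple normal crossing, and we use additive and multiplicative notation for line bundles.
The symbol $\CP(Q)$ denotes the bundle of rank one quotients of $Q$, and $Q$ is nef if $\OO_{\CP(Q)}(1)$ is nef.
Pullbacks are often omitted from intersection numbers.
For standard facts on positivity and volumes, see \cite{La}.

\section{Preliminaries}

\subsection{Logarithmic vanishing}
We use the following theorem of Esnault and Viehweg.

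\begin{theorem}[{\cite[6.2]{EV}}]\label{thm:EV}
Let $Y$ be a smooth projective variety of dimension $n$ and let $B=\sum B_j$ be a reduced snc divisor with affine complement.
Let $L$ be a line bundle with $L^N\simeq \OO_Y(\sum a_jB_j)$ for integers $0<a_j<N$. Then
$$
H^q(Y,\Omega_Y^p(\log B)\otimes L^{-1})=0\qquad\text{for } p+q\neq n .
$$
\end{theorem}

The next consequence is known; compare \cite{AMPW}. We include the deduction to have it in the precise form that we need.

\begin{proposition}\label{prop:vanishing}
Let $Y$ be a smooth projective variety of dimension $n$ and let $B$ be a reduced snc divisor on $Y$.
Let $L$ be a line bundle with $L\sim_\Q A+\Delta$, where $A$ is an ample $\Q$-divisor and $\Delta$ is a $\Q$-divisor supported on $B$ with coefficients in $[0,1)$. Then
$$
H^q(Y,\Omega_Y^p(\log B)\otimes L^{-1})=0\qquad\text{for } p+q< n .
$$
\end{proposition}

\begin{proof}
Replacing $A$ and $\Delta$ by $A-\epsilon B$ and $\Delta+\epsilon B$ for a small rational $\epsilon>0$, we may assume that each component of $B$ has coefficient in $(0,1)$.
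For a sufficiently divisible $N\geq 2$, a general member $H\in |NA|$ is smooth and very ample, $B+H$ is snc, and $L^N\simeq \OO_Y(H+N\Delta)$.
The complement of $B+H$ is affine, because $B+mH$ is ample for $m\gg 0$.
Theorem \ref{thm:EV} thus gives
$$
H^q(Y,\Omega_Y^p(\log (B+H))\otimes L^{-1})=0\qquad\text{for } p+q<n .
$$
Now tensor the residue sequence
$$
0\longrightarrow \Omega^p_Y(\log B)\longrightarrow \Omega^p_Y(\log (B+H))\longrightarrow \Omega_H^{p-1}(\log B|_H)\longrightarrow 0
$$
with $L^{-1}$. For $p+q<n$, the group in the proposition is then a quotient of
$$
H^{q-1}(H,\Omega_H^{p-1}(\log B|_H)\otimes L^{-1}|_H).
$$
This is zero if $p=0$ or $q=0$, which settles $n\leq 2$.
For $n\geq 3$ it is zero by induction on $n$, since the restrictions of $B$, $L$, $A$ and $\Delta$ to $H$ satisfy the hypotheses and $p+q-2<n-1$.
\end{proof}

We will apply this together with the following standard form of Kodaira's lemma.

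\begin{lemma}\label{lem:kodaira}
Let $N$ be a big line bundle on a smooth projective variety $W$ and let $Z\subsetneq W$ be closed.
Then there are a birational morphism $\rho:Y\to W$ from a smooth projective variety, an ample $\Q$-divisor $A$, an effective $\Q$-divisor $E$ and a reduced snc divisor $B$ on $Y$ such that
$$
\rho^\ast N\sim_\Q A+E\qquad\text{and}\qquad \Supp E\cup \rho^{-1}(Z)\subset B .
$$
\end{lemma}

\begin{proof}
Write $N\sim_\Q A_0+E_0$ with $A_0$ ample and $E_0$ effective.
Choose a sequence $\rho:Y\to W$ of blow-ups in smooth centres such that the exceptional locus and the preimage of $Z\cup\Supp E_0$ lie in an snc divisor $B$.
There is an effective exceptional divisor $F$ such that $-F$ is $\rho$-ample.
For small rational $\epsilon>0$, take $A=\rho^\ast A_0-\epsilon F$ and $E=\rho^\ast E_0+\epsilon F$.
\end{proof}

\subsection{Numerical dimension}\label{subsec:nu}
Let $N$ be a line bundle on a smooth projective variety $X$ of dimension $n$, and fix an ample divisor $H$.
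An \emph{approximation} of $N$ consists of birational morphisms $\mu_j:X_j\to X$ from smooth projective varieties, one for each $j\geq 1$, together with decompositions
\begin{equation}\label{eq:approx}
\mu_j^\ast\left(N+\tfrac1j H\right)\sim_\Q P_j+E_j ,
\end{equation}
where $P_j$ is a nef and $E_j$ an effective $\Q$-divisor.
Approximations exist if and only if $N$ is pseudo-effective.

\begin{definition}
If $N$ is pseudo-effective, then $\nu(N)$ is the largest $r\in\{0,\dots,n\}$ such that some approximation of $N$ satisfies
$$
\inf_j\ P_j^r\cdot H^{n-r}>0 .
$$
Otherwise, $\nu(N)=-\infty$.
\end{definition}

This is the numerical dimension defined by movable intersection products in \cite{BDPP}.
For nef $N$, it is the largest $r$ with $N^r\cdot H^{n-r}>0$.

We always have $\kappa(N)\leq \nu(N)$.
Indeed, suppose that $r=\kappa(N)\geq 0$.
Resolving the base locus of $|mN|$ for sufficiently divisible $m$ gives $\mu^\ast N\sim_\Q P+E$, where $E$ is effective and $P$ is semi-ample of Iitaka dimension $r$.
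Then $P^r\cdot H^{n-r}>0$, and we may take $P_j=P+\frac1j\mu^\ast H$.

\section{Twisted one-forms on generically finite covers}

Theorems \ref{thm:line} and \ref{thm:main} both rest on the following statement.
Note that it concerns sections of the pullback of the cotangent bundle of $X$, rather than forms on the cover.

\begin{theorem}\label{thm:cover}
Let $g:W\to X$ be a generically finite surjective morphism of smooth projective varieties, and let $D$ be a reduced snc divisor on $X$.
Let $M$ be a nef line bundle on $W$ such that $g^\ast(K_X+D)+M$ is big.
Then every section of $g^\ast\Omega^1_X(\log D)\otimes M$ has a zero.
\end{theorem}

\begin{proof}
Put $n=\dim X$ and suppose that $\theta$ is a section without zeros.

\medskip
\textbf{Step 1.} \emph{Choice of a model.}

Apply Lemma \ref{lem:kodaira} to $N=g^\ast(K_X+D)+M$ and $Z=g^{-1}(D)$.
The pullback of $M$ to $Y$ is nef, and the pullback of $\theta$, as a section of the pulled back vector bundle, has no zeros.
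We keep the names $M$ and $\theta$ for these pullbacks, and put
$$
f=g\circ\rho:Y\to X,\qquad \mathcal V=f^\ast\Omega^1_X(\log D),\qquad K=\det \mathcal V=f^\ast(K_X+D).
$$
Thus $K+M\sim_\Q A+E$, with $A$ ample and $E$ effective, and the snc divisor $B$ contains $\Supp E$ and $f^{-1}(D)$.
For $0\leq i\leq n$, define the line bundle
$$
L_i=K+iM-\lfloor E\rfloor .
$$
If $i\geq 1$, then
$$
L_i\sim_\Q \bigl(A+(i-1)M\bigr)+\bigl(E-\lfloor E\rfloor\bigr),
$$
and the first summand is ample because $M$ is nef.
By Proposition \ref{prop:vanishing},
\begin{equation}\label{eq:vanishing}
H^q(Y,\Omega^p_Y(\log B)\otimes L_i^{-1})=0\qquad\text{for } p+q<n \text{ and } i\geq 1 .
\end{equation}
No positivity of $L_0$ will be needed.

\medskip
\textbf{Step 2.} \emph{Two Koszul complexes.}

Since $f^{-1}(D)\subset B$, pulling back logarithmic forms defines a map
$$
df:\mathcal V\longrightarrow \Omega^1_Y(\log B).
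$$
It is an isomorphism at the generic point, because $f$ is generically \'etale.
Let $\theta'\in H^0(Y,\Omega^1_Y(\log B)\otimes M)$ be the image of $\theta$; this section may have zeros.
For $0\leq p\leq n$, put
\begin{align*}
\mathcal C^p&=\textstyle\bigwedge^p\mathcal V\otimes K^{-1}\otimes M^{p-n},\\
\mathcal D^p&=\Omega^p_Y(\log B)\otimes K^{-1}\otimes M^{p-n}\otimes \OO_Y(\lfloor E\rfloor)
=\Omega_Y^p(\log B)\otimes L_{n-p}^{-1}.
\end{align*}
Wedge product with $\theta$, respectively $\theta'$, makes $\mathcal C^\bullet$ and $\mathcal D^\bullet$ into complexes.
The maps $\bigwedge^p df$, together with the inclusion $\OO_Y\subset\OO_Y(\lfloor E\rfloor)$, define a morphism of complexes
$$
\varphi:\mathcal C^\bullet\longrightarrow \mathcal D^\bullet
$$
which is an isomorphism at the generic point.

We have $\mathcal C^n=\OO_Y$, and so $s=\varphi(1)$ is a nonzero element of $H^0(Y,\mathcal D^n)$.
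Moreover, $\mathcal C^\bullet$ is a twist of the Koszul complex of a nowhere vanishing section of a vector bundle of rank $n$.
It is therefore exact, and $\HH^n(Y,\mathcal C^\bullet)=0$.

\medskip
\textbf{Step 3.} \emph{The contradiction.}

Consider the exact sequence of complexes
$$
0\longrightarrow \mathcal D^n[-n]\longrightarrow \mathcal D^\bullet\longrightarrow \mathcal D^{<n}\longrightarrow 0,
$$
where $\mathcal D^{<n}$ consists of the terms of degree $0,\dots,n-1$.
By (\ref{eq:vanishing}), we have $H^{n-1-p}(Y,\mathcal D^p)=0$ for $0\leq p\leq n-1$.
The hypercohomology spectral sequence gives $\HH^{n-1}(Y,\mathcal D^{<n})=0$.
Hence the lower horizontal map in the commutative diagram
$$
\begin{CD}
H^0(Y,\mathcal C^n) @>>> \HH^n(Y,\mathcal C^\bullet)\\
@V{\varphi}VV @VV{\varphi}V\\
H^0(Y,\mathcal D^n) @>>> \HH^n(Y,\mathcal D^\bullet)
\end{CD}
$$
is injective.
As the upper right group is zero, we get $s=0$. This contradicts Step 2.
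\end{proof}

\section{Nef quotients of arbitrary rank}

Let $X$, $D$ and $Q$ be as in Theorem \ref{thm:main}, and assume that $N=K_X+D$ is pseudo-effective.
Let $\pi:\CP(Q)\to X$ be the projection and let $\xi$ be the class of $\OO_{\CP(Q)}(1)$.
Fix an ample divisor $H$ on $X$. Since $Q$ is nef,
$$
G=\xi+\pi^\ast H
$$
is ample on the $(n+k-1)$-dimensional variety $\CP(Q)$.

\begin{proposition}\label{prop:numerical}
Every approximation (\ref{eq:approx}) of $N$ satisfies
$$
\inf_j\ (P_j+\xi)^n\cdot G^{k-1}=0,
$$
where the intersection numbers are computed on $\CP(\mu_j^\ast Q)$.
\end{proposition}

\begin{proof}
These numbers are non-negative, because all classes involved are nef.
Suppose that their infimum $c$ is positive.

Choose $m$ such that $mG$ is very ample, and let $W\subset\CP(Q)$ be the intersection of $k-1$ very general members of $|mG|$. For $k=1$, this means $W=\CP(Q)=X$.
By Bertini's theorem, $W$ is smooth and irreducible of dimension $n$.
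It meets every fibre $\CP^{k-1}$ of $\pi$, so $g=\pi|_W:W\to X$ is surjective and generically finite.

Let $W_j\subset \CP(\mu_j^\ast Q)$ be the preimage of $W$.
There are only countably many $j$, so we may apply Bertini's theorem to all the base point free pullbacks of $|mG|$ at once.
Thus each $W_j$ is smooth of pure dimension $n$, and none of its components lies over $\Supp E_j$ or over the exceptional locus of $\mu_j$.
It follows that $W_j\to W$ is birational and that $E_j$ pulls back to an effective $\Q$-divisor on $W_j$.

The volume is a birational invariant, it does not decrease when an effective divisor is added, and for a nef class it is the top self-intersection number. Therefore
$$
\vol\left(W,\ g^\ast N+\tfrac1j g^\ast H+\xi|_W\right)\ \geq\ (P_j+\xi)^n\cdot W_j\ \geq\ m^{k-1}c
$$
for all $j$. By continuity of the volume, $g^\ast N+\xi|_W$ is big.

On the other hand, $M=\OO_{\CP(Q)}(1)|_W$ is nef, and the composition
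$$
g^\ast T_X(-\log D)\longrightarrow g^\ast Q\longrightarrow M
$$
is surjective. It defines a section of $g^\ast\Omega^1_X(\log D)\otimes M$ without zeros, contrary to Theorem \ref{thm:cover}.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}

The threefold will be a resolved quotient of the product of a surface and an elliptic curve by an involution, as in the construction of Borcea \cite{Bor} and Voisin \cite{Vo}.
Here the surface is of general type and the fixed curves are rational.

\subsection{The threefold}
Let $C\subset \CP^2$ be the curve $w^4=u^4+v^4$, of genus three, and let $\sigma$ be the automorphism $w\mapsto iw$.
Both $\sigma$ and $\sigma^2$ fix exactly the four points with $w=0$, and $\sigma$ multiplies a suitable local coordinate at each of them by $i$.
Let $F$ be an elliptic curve with nonzero one-form $dz$, and put $S=C\times C$.
The automorphism
$$
\gamma=(\sigma,\sigma,-1)
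$$
of $S\times F$ generates a group $\Gamma$ of order four.
This group acts freely on $S$ outside a set $\Sigma$ of sixteen fixed points.
At each point of $\Sigma$ we fix coordinates with $\gamma(x,y)=(ix,iy)$.

Let $b:\widehat S\to S$ be the blow-up of $\Sigma$, with exceptional divisor $\widehat\Delta$.
It has local coordinates $(t,x)$ with $y=tx$, in which $\gamma(t,x)=(t,ix)$.
The second chart is symmetric, and we omit it throughout.
Hence the quotient
$$
q:\widehat S\longrightarrow S'=\widehat S/\langle\gamma^2\rangle
$$
is a smooth surface, with local coordinates $t$ and $s=x^2$ along $\Delta=q(\widehat\Delta)$.
On $S'\times F$, the map $\gamma$ induces an involution $\iota$ with fixed locus $\Delta\times F[2]$.
Near a fixed point, it is given by $(t,s,z)\mapsto (t,-s,-z)$.

The quotient $X_0=(S'\times F)/\langle\iota\rangle$ thus has transversal $A_1$-singularities along disjoint smooth curves.
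Let $X\to X_0$ be the blow-up of these curves. It is a crepant resolution.

\begin{lemma}\label{lem:invariants}
The threefold $X$ is simply connected, $K_X$ is nef and $\kappa(X)=2$.
\end{lemma}

\begin{proof}
From $b^\ast K_S+\widehat\Delta=K_{\widehat S}=q^\ast K_{S'}+\widehat\Delta$ we see that $K_{S'}$ is nef and big.
The map $S'\times F\to X_0$ is \'etale in codimension one and $X\to X_0$ is crepant.
Hence $K_X$ is nef and $\kappa(X)=2$.

Next, $X$ is a resolution of $(S\times F)/\Gamma$.
Resolving quotient singularities does not change the fundamental group \cite[Theorem 7.8]{Kol}.
Choose a $\Gamma$-fixed base point $o\in C\times C\times F$.
Paths lift along the quotient map of a finite group, so every loop at the image of $o$ lifts to a loop at $o$.
The fundamental group of the quotient is therefore generated by the images of the fundamental groups of the three coordinate curves through $o$.
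These curves are $\Gamma$-invariant, and they map to the quotient through $C/\langle\sigma\rangle\simeq\CP^1$ or $F/\langle-1\rangle\simeq\CP^1$.
So all three images are trivial.
\end{proof}

\subsection{The twisted one-form}
Let $\bar A$ be an ample line bundle on $\bar S=S/\Gamma$.
We write $A$ for its pullbacks, which carry natural linearizations. Near $\Sigma$ we trivialize $A$ by invariant sections.

\begin{lemma}\label{lem:form}
For $m\gg0$ there are sections $\eta\in H^0(S,\Omega^1_S\otimes A^m)$ and $a\in H^0(S,A^m)$ with the following properties:
\begin{enumerate}[(1)]
\item $\gamma^\ast\eta=-\eta$ and $\gamma^\ast a=a$;
\item at each $p\in\Sigma$, we have $a(p)=0$ and $\eta\equiv c_p(x\,dy-y\,dx)$ modulo $\mathfrak m_p^2\,\Omega^1_S$, for some $c_p\neq0$;
\item $\eta$ and $a$ have no common zero on $S\setminus\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal F\subset\Omega^1_S$ be the sheaf of those forms which, at each $p\in\Sigma$, are congruent to a constant multiple of $x\,dy-y\,dx$ modulo $\mathfrak m_p^2\,\Omega^1_S$.
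This is a $\Gamma$-invariant coherent subsheaf.
Let $\mathcal F^-$ be the $(-1)$-eigensheaf of $\gamma$ in its direct image on $\bar S$.
Away from the image $\bar\Sigma$ of $\Sigma$, the sheaf $\mathcal F^-$ is locally free of rank two and pulls back to $\Omega^1_S$.

Choose $m$ such that $\mathcal F^-\otimes\bar A^m$ and $\mathcal I_{\bar\Sigma}\otimes\bar A^m$ are globally generated.
A general section $\eta$ of the first sheaf has only finitely many zeros on the surface $\bar S\setminus\bar\Sigma$.
It also has $c_p\neq 0$ for all $p$, because $x\,dy-y\,dx$ is a local section of $\mathcal F^-$.
Finally, let $a$ be a section of the second sheaf which is nonzero at these finitely many zeros.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Take $m$ so large that Lemma \ref{lem:form} applies and $A^m(-2\widehat\Delta)$ is ample on $\widehat S$.
The $A^m$-valued form
$$
\Theta=\eta+a\,dz
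$$
on $S\times F$ satisfies $\gamma^\ast\Theta=-\Theta$ and has no zeros outside $\Sigma\times F$.
Being invariant under $\gamma^2$, it descends to a form without zeros on $(S'\setminus\Delta)\times F$.

We examine it along $\Delta\times F$.
By item (1) of Lemma \ref{lem:form}, the Taylor series of the coefficients of $\eta$ at $p\in\Sigma$ have terms only in degrees $d\equiv 1 \pmod 4$.
The linear part gives
$$
c_p(x\,dy-y\,dx)=c_p\,x^2dt=c_p\,s\,dt.
$$
The part of degree $d\geq5$ has the shape
$$
x^d\bigl(\alpha(t)\,dx+\beta(t)\,x\,dt\bigr)=\tfrac12 s^{(d-1)/2}\alpha(t)\,ds+s^{(d+1)/2}\beta(t)\,dt ,
$$
which is divisible by $s^2$.
The function $a$ is invariant and vanishes at $p$, so it vanishes to order at least four and is divisible by $s^2$ as well.
Altogether,
\begin{equation}\label{eq:local}
\Theta=s\,(c_p\,dt+s\,\vartheta)
\end{equation}
for a holomorphic one-form $\vartheta$.
Hence $\Theta$ is a nowhere vanishing section of $\Omega^1_{S'\times F}\otimes M'$, where $M'$ is the pullback of the line bundle $A^m(-\Delta)$ on $S'$.
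The latter is ample, since $q^\ast\Delta=2\widehat\Delta$. In particular, $M'$ is nef.

Let $\iota$ act on $M'$ by the negative of the natural action.
Then both $\Theta$ and the local generator $s$ of $M'$ are invariant.
In particular, $\iota$ acts trivially on the fibres of $M'$ over its fixed locus, so $M'$ descends to a nef line bundle on $X_0$.
Let $M$ be its pullback to $X$.
The form $\Theta$ gives a nowhere vanishing section $\theta$ of $\Omega^1_X\otimes M$ outside the exceptional divisor of $X\to X_0$.

It remains to extend $\theta$ across that divisor.
Locally, $\theta$ is represented by the invariant form $c_p\,dt+s\,\vartheta$ from (\ref{eq:local}).
Invariant one-forms are generated over the invariant functions by $dt$, $s\,ds$, $z\,ds$, $s\,dz$ and $z\,dz$.
In the chart of $X$ with coordinates $t$, $e=s^2$ and $h=z/s$, we have
$$
s\,ds=\tfrac12 de,\qquad z\,ds=\tfrac12 h\,de,\qquad s\,dz=e\,dh+\tfrac12h\,de,\qquad z\,dz=h\cdot s\,dz .
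$$
These forms are holomorphic and do not involve $dt$. The same holds in the chart with $s$ and $z$ interchanged.
So $\theta$ extends holomorphically, and along the exceptional divisor its $dt$-coefficient equals $c_p\neq0$.
Thus $\theta$ has no zeros on $X$. Together with Lemma \ref{lem:invariants}, this proves the theorem.
\end{proof}

\begin{remark}
The line bundle $M$ has numerical dimension two.
By Bott's theorem \cite{Bot}, the normal bundle $N$ of a regular holomorphic foliation of codimension one satisfies $c_1(N)^2=0$ in complex cohomology.
The subbundle $\ker\theta\subset T_X$ is therefore not integrable.
\end{remark}

\section{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:line}]
This is Theorem \ref{thm:cover} with $W=X$ and $D=0$.
The last assertion holds because the sum of a big and a nef line bundle is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
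We may assume that $N=K_X+D$ is pseudo-effective, and we use the notation of Proposition \ref{prop:numerical}.
Since $P_j$, $\xi$ and $H$ are nef, all terms in the expansion of
$$
I_j=(P_j+\xi)^n\cdot(\xi+H)^{k-1}
$$
are non-negative. By Proposition \ref{prop:numerical}, $\inf_j I_j=0$ for every approximation of $N$.

Put $r=\nu(N)$ and choose an approximation with $\inf_jP_j^r\cdot H^{n-r}>0$.
Suppose that $r>n-k$, that is, $n-r\leq k-1$. Then
$$
I_j\ \geq\ \bigl(P_j^r\cdot\xi^{n-r}\bigr)\cdot\bigl(H^{n-r}\cdot\xi^{k-1-n+r}\bigr)=P_j^r\cdot H^{n-r},
$$
where the last number is computed on $X_j$, and where we use that $\xi^{k-1}$ has degree one on the fibres of $\CP(\mu_j^\ast Q)\to X_j$.
This contradicts $\inf_jI_j=0$.
Together with the inequality $\kappa\leq\nu$ from Section \ref{subsec:nu}, this proves (1).

Similarly, $0\leq \xi^n\cdot G^{k-1}\leq I_j$ for all $j$, and so $\xi^n\cdot G^{k-1}=0$.
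As $\xi$ is nef and $G$ is ample, $\xi$ has numerical dimension at most $n-1$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniruled}]
If $\OO_{\CP(Q)}(1)$ is nef and big, its numerical dimension is $n+k-1\geq n$, where $k$ is the rank of $Q$.
By item (2) of Theorem \ref{thm:main}, $K_X$ is not pseudo-effective.
Hence $X$ is uniruled by \cite[Corollary 0.3]{BDPP}.
\end{proof}

\end{document}
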